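\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Remark}[Definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathfrak{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Critical steady state of the Hartree equation]{Stability of the
critical homogeneous steady state of the Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homogeneous Fermi gas in $\R^3$ at positive temperature, with an attractive
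short-range interaction, satisfies the Penrose condition exactly when the
coupling constant is below a critical value. We prove that the gas is still
asymptotically stable under the nonlinear Hartree flow at the critical
coupling, where the Penrose condition fails. The mean-field potential then
decays like $t^{-1}$ in $L^\infty$, instead of the free rate $t^{-3}$, and this
rate is optimal. The admissible size of the perturbation is uniform up to the
threshold, and above the threshold the gas is nonlinearly unstable.
\end{abstract}

\maketitle

%==========================================================================%
\section{Introduction}
%==========================================================================%

This paper concerns the Hartree equation for infinitely many particles with an
attractive interaction,
\begin{equation}\label{eq:H}\tag{H}
 i\partial_t\gamma=\bigl[-\Delta-\kappa\,w*\rho[\gamma],\,\gamma\bigr],
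 \qquad \gamma(0)=\gamma_\mu+Q_0 .
\end{equation}
Here $\gamma(t)$ is a bounded self-adjoint operator on $L^2(\R^3)$,
$\rho[\gamma](x)=\gamma(x,x)$ is its density, $\kappa\ge0$ is the coupling
constant, and $\gamma_\mu\coloneqq\mu(-\Delta)$ is a homogeneous steady state.
We always assume that
\begin{itemize}
\item $\mu\in C^\infty([0,\infty))$ is positive and nonincreasing, and decays
 rapidly together with all its derivatives;
\item $\hat w$ is smooth, real and radial, $\hat w\le\hat w(0)=1$, and
 $|\nabla^n\hat w(k)|\le C_n\jb{k}^{-2-n}$ for all $n\ge0$.
\end{itemize}
Examples are the Fermi--Dirac and Boltzmann distributions at any positive
temperature, and the Yukawa potential $\hat w(k)=(1+|k|^2)^{-1}$.

The study of \eqref{eq:H} near $\gamma_\mu$ was begun by Lewin and Sabin
\cite{LS1,LS2}, who proved asymptotic stability in two dimensions. Scattering
in three and more dimensions was obtained in \cite{BHS,CHP,CdS,Ha}. Phase
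mixing estimates, which give the free rate $t^{-3}$ in $\R^3$, were proved in
\cite{Sm,Y}, and a small exchange term was included in \cite{NY}. Each of these
results requires the linear response to have a bounded inverse. This is the
Penrose condition, which asks that the dispersion function stay away from
zero. In our setting it is decided by the constant
\[
 \kappa_c\coloneqq4\pi^2\Bigl(\int_0^\infty\mu(u^2)\dd u\Bigr)^{-1},
\]
which corresponds to the Stoner or Pomeranchuk threshold of the physics
literature.
\begin{enumerate}
\item If $\kappa<\kappa_c$, the Penrose condition holds (see
 Lemma~\ref{lem:D}). By Borie, Hadama and Sabin \cite[Theorem~1]{BHS}, small
 perturbations scatter and their density belongs to $L^2_tH^{1/2}_x$. The
 required smallness depends on $\kappa$.
\item If $\kappa>\kappa_c$, the linear response is not invertible (compare
 \cite[Section~2]{LS2}), and the linearized equation has growing modes.
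\end{enumerate}
At $\kappa=\kappa_c$ there is no growing mode, but the Penrose condition fails
at zero frequency. As far as we know, the nonlinear stability of this critical
state has not been decided.

\subsection{Main result}

We show that the critical state is asymptotically stable. For a real potential
$V$ that is bounded on bounded time intervals, let $U_V(t,s)$ be the unitary
propagator of $-\Delta+V(t)$, and write
$\cU_V(t,s)B\coloneqq U_V(t,s)BU_V(t,s)^*$. Our assumptions imply that
$w\in L^1$ and that convolution with $w$ maps $L^p$ to $W^{2,p}$ for
$1<p<\infty$. In particular it maps $L^{8/5}$ to $L^\infty$.

\begin{Definition}\label{def:sol}
Let $T\in(0,\infty]$. A solution to \eqref{eq:H} on $[0,T)$ is a family
\[
 \gamma(t)=\cU_V(t,0)(\gamma_\mu+Q_0),\qquad V=-\kappa\,w*\rho,
\]
where $\rho\colon[0,T)\to L^{8/5}(\R^3;\R)$ is measurable and locally bounded,
and $Q(t)\coloneqq\gamma(t)-\gamma_\mu$ is locally trace class with density
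$\rho(t)$ for every $t$. It is global if $T=\infty$.
\end{Definition}

For an operator $B$ with kernel $B(x,x')$, put
$\tilde B\coloneqq(1-\Delta_x)(1-\Delta_{x'})B$ and
\[
 \|B\|_{Y^q}\coloneqq\int_{\R^3}\|\tilde B(x,x-y)\|_{L^q_x}\dd y,\qquad
 \|B\|_Y\coloneqq\|B\|_{Y^1}+\|B\|_{Y^2}.
\]

\begin{Theorem}\label{thm:main}
There is $\varepsilon_*>0$, depending only on $\mu$ and $w$, such that for
every $\kappa\in[0,\kappa_c]$ and every self-adjoint $Q_0$ with
$\|Q_0\|_Y\le\varepsilon_*$, problem \eqref{eq:H} has a unique global
solution. For $t\ge0$ it satisfies
\begin{equation}\label{eq:rates}
\begin{aligned}
 \|V(t)\|_q&\le C_q\|Q_0\|_Y\jb{t}^{-(1-\frac1q)},&&\tfrac32<q\le\infty,\\
 \|\nabla V(t)\|_q&\le C_q\|Q_0\|_Y\jb{t}^{-(1-\frac1q)-\frac13},
   &&\tfrac32<q\le3,\\
 \|\rho(t)\|_q&\le C_q\|Q_0\|_Y\jb{t}^{-(1-\frac1q)},&&\tfrac32<q\le\tfrac85.
\end{aligned}
\end{equation}
Moreover $\|Q(t)\|_{\Sc^2}\le C\|Q_0\|_Y$, and $e^{-it\Delta}Q(t)e^{it\Delta}$
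converges in the Hilbert--Schmidt class $\Sc^2$ as $t\to\infty$. The constants
do not depend on $\kappa$.
\end{Theorem}

At the threshold the rate for $V$ cannot be improved. Below,
$\hat B(\xi,\xi')$ denotes the kernel of $B$ in momentum variables.

\begin{Theorem}\label{thm:sharp}
Let $\kappa=\kappa_c$. Let $Q_*$ be self-adjoint with a Schwartz kernel and
\[
 \Gamma\coloneqq\int_{\R^3}|\xi|^{-1}\hat Q_*(\xi,\xi)\dd\xi\neq0,
\]
which holds for instance if $0\ne Q_*\ge0$. For all small $\varepsilon>0$, the
solution with $Q_0=\varepsilon Q_*$ satisfies
\[
 \liminf_{t\to\infty}t^{1-\frac1q}\|V(t)\|_q>0,\qquad\tfrac32<q\le\infty .
\]
\end{Theorem}

\begin{Remark}
(1) Proposition~\ref{prop:unstable} gives nonlinear instability for
$\kappa>\kappa_c$. Thus $\gamma_\mu$ is stable, from data in $Y$ to densities
in $L^{8/5}$, if and only if $\kappa\le\kappa_c$.

(2) Theorem~\ref{thm:sharp} with $q=2$ shows that $V$ and $\rho$ do not belong
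to $L^2_{t,x}$. These solutions therefore lie outside the spaces used in
\cite{BHS,Ha,LS2}.

(3) We make no claim about zero temperature, contact interactions, or the
classical limit.
\end{Remark}

The plan of the proof is taken from Miyake, Wakui and Yamada \cite{MWY}, who
treated the critical constant state of a Keller--Segel system. There the
linear decay rate degenerates from $|k|^2$ to $|k|^4$. They cut the
fundamental solution into a degenerate low-frequency part and a regular part,
estimate each on its own time scale, and use the faster decay of gradients to
close time-weighted bilinear estimates.

Equation \eqref{eq:H} has no dissipation, but a similar structure appears in
the equation for the density. For $\kappa$ near $\kappa_c$ and small $k$, its
Green function is, up to a regular part and a bounded factor,
\[
 |k|e^{-th(|k|)},\qquad h(|k|)\sim(\kappa_c-\kappa)|k|+|k|^3 .
\]
The cubic rate is well known in the physics of critical Fermi systems
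\cite{He}. It also occurs in the magnetic part of the linearized
Vlasov--Maxwell system \cite{HNR}.

The main difficulty is that this slow mode decays too slowly for a direct
estimate of the nonlinearity. We subtract from $Q$ the static response of the
gas to the slow part $V_2$ of the potential. This adiabatic change of unknown
is similar in spirit to the shifted distribution function of \cite{HNR}.
Afterwards every quadratic term contains one of three better factors: the
gradient $\nabla V$, the time derivative $\partial_tV_2$, or the regular part
$V_1$. Terms with one of the last two factors are handled by a Schatten class
estimate involving three different times.

\subsection{Organization}

Section~\ref{sec:lin} contains the decomposition of the Green function and
its decay estimates. In Section~\ref{sec:nonlin} we derive the bilinear
estimates and prove Theorems~\ref{thm:main} and~\ref{thm:sharp}. Uniqueness
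and the instability for $\kappa>\kappa_c$ are left to Appendix~\ref{sec:app}.

\subsection{Notation}

We write $\hat f(k)=\int e^{-ik\cdot x}f\dd x$, $r=|k|$,
$\jb t=\sqrt{1+t^2}$, and $\|\cdot\|_p$ for the norm of $L^p(\R^3)$. Set
\[
 \sigma_p\coloneqq3\Bigl(1-\frac1p\Bigr),\qquad p_1\coloneqq\frac{10}7,\qquad
 p_2\coloneqq\frac85,
\]
so that $\sigma_{p_1}=9/10$, $\sigma_{3/2}=1$ and $\sigma_{p_2}=9/8$. Let
$U_0(t)=e^{it\Delta}$, $\cU_0(t)B=U_0(t)BU_0(-t)$, $J_yf=f(\cdot-y)$, and
$K=(1-\Delta)^{-1}$. The convolution kernel of $K$ lies in $L^1\cap L^2$. The
Schatten classes are denoted by $\Sc^\ell$; see \cite{Si} for H\"older's
inequality and complex interpolation in them. Integrals of operators are
understood weakly. Put
\[
 \|B\|_{\cD^p}\coloneqq\sup\bigl\{\|aBb\|_{\Sc^1}:
 a,b\in L^\infty_c,\ \|a\|_{2p'},\|b\|_{2p'}\le1\bigr\}.
\]
If this is finite, then $B$ is locally trace class, and
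$\Tr(aBb)=\int ab\,\rho[B]$ gives $\|\rho[B]\|_p\le\|B\|_{\cD^p}$. The
constants $c,C>0$ may depend on $\mu$, $w$ and the exponents, but not on
$\kappa\in[0,\kappa_c]$.

%==========================================================================%
\section{Linearized equation}\label{sec:lin}
%==========================================================================%

The linear response of the gas to a potential $V$ is
\[
 Q_L(t)\coloneqq-i\int_0^t\cU_0(t-s)[V(s),\gamma_\mu]\dd s .
\]
Let
\[
 m(u)\coloneqq(2\pi)^{-3}\int_{\R^2}\mu(u^2+|\eta|^2)\dd\eta
 =\frac1{8\pi^2}\int_{u^2}^\infty\mu(E)\dd E,\qquad
 \beta(r)\coloneqq\kappa\hat w(k).
\]
The momentum kernel of $[V,\gamma_\mu]$ is
$(2\pi)^{-3}\hat V(\xi-\xi')(\mu(|\xi'|^2)-\mu(|\xi|^2))$, and
$\widehat{\rho[B]}(k)=\int\hat B(\xi+\frac k2,\xi-\frac k2)\dd\xi$. Hence, as
in \cite[Proposition~1]{LS2}, the equation $\rho=\rho[Q_L]+f$ with
$V=-\kappa w*\rho$ reads
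\begin{equation}\label{eq:Volterra}
\begin{gathered}
 \hat\rho(t,k)=\hat f(t,k)+\int_0^t\mathcal K(t-s,r)\hat\rho(s,k)\dd s,\\
 \mathcal K(t,r)\coloneqq2\beta(r)\sin(tr^2)\,\hat m(2tr).
\end{gathered}
\end{equation}
Let $X$ be the Banach space of measurable real $f$ with
\[
 \|f\|_X\coloneqq\max_{p\in\{p_1,p_2\}}\ \sup_{t\ge0}\
 \jb t^{\sigma_p}\|f(t)\|_p<\infty .
\]
By H\"older's inequality, $\|f(t)\|_p\le\jb t^{-\sigma_p}\|f\|_X$ for all
$p\in[p_1,p_2]$. The goal of this section is the following.

\begin{Proposition}\label{prop:lin}
Let $\kappa\le\kappa_c$ and $\|f\|_X\le1$. Let $\rho$ solve
\eqref{eq:Volterra} and put $V=-\kappa w*\rho$. Then \eqref{eq:rates} holds
with $\|Q_0\|_Y$ replaced by $1$. Moreover $V=V_1+V_2$, where $V_1,V_2$ are
real and linear in $f$, $V_2(0)=0$, $\hat V_2(t)$ is supported in
$\{|k|\le1\}$, and
\begin{align}
 \|V_1(t)\|_{W^{2,p_2}}+\|\partial_tV_2(t)\|_{p_2}&\le C\jb t^{-1},
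   \label{eq:l1}\\
 \|V_1(t)\|_{W^{2,3/2}}+\|\partial_tV_2(t)\|_{3/2}&\le C\jb t^{-11/12},
   \label{eq:l2}\\
 \|\nabla V(t)\|_{W^{1,3/2}}&\le C\jb t^{-7/12},\label{eq:l3}\\
 \|V(t)\|_q+\|V_2(t)\|_q&\le C_q\jb t^{-\sigma_q/3},\quad
   \tfrac32<q\le\infty.\label{eq:l4}
\end{align}
\end{Proposition}

We will write the solution of \eqref{eq:Volterra} as
\begin{equation}\label{eq:Green}
 \rho(t)=f(t)+\int_0^t\bigl(F_1(t-s)+F_2(t-s)\bigr)f(s)\dd s,
\end{equation}
with radial Fourier multipliers $F_1(t)$, $F_2(t)$ defined in
Section~\ref{ss:F}. The proposition rests on two lemmas, in both of which
$\kappa\le\kappa_c$.

\begin{Lemma}\label{lem:F2}
For $1\le p\le q\le\infty$, $l\in\{0,1\}$, $j\in\{0,1,2\}$ and $t\ge0$,
\[
 \|\partial_t^l\nabla^jF_2(t)g\|_q\le
 C\jb t^{-l-\frac13(1+j+\sigma_q-\sigma_p)}\|g\|_p .
\]
\end{Lemma}

\begin{Lemma}\label{lem:F1}
For $1<p<\infty$ and $t>0$,
\[
 \|F_1(t)g\|_p\le Ct^{-1/2}\jb t^{-1/2}\|g\|_p .
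\]
\end{Lemma}

\subsection{Estimates associated with the dispersion function}

Let $\lambda$ be the Laplace variable and $z\coloneqq\lambda/(2r)$. The
Laplace transform of $\mathcal K$ is $\beta\chi$, and the dispersion function
is $D$, where
\begin{equation}\label{eq:chi}
 \chi(z,r)\coloneqq\int_0^\infty e^{-zs}\frac{\sin(rs/2)}r\hat m(s)\dd s,
 \qquad D(z,r)\coloneqq1-\beta(r)\chi(z,r).
\end{equation}
Since $m$ is an even Schwartz function, $\chi$ is smooth on
$\{\re z\ge0\}\times\R$, even in $r$, and $|\chi|\le C\jb r^{-1}$. Integration
by parts gives, for $r$ in bounded sets,
\begin{equation}\label{eq:chidecay}
 |\partial_z^j\partial_r^n\chi|\le C_{j,n}\jb z^{-1-j}.
\end{equation}
Set
\[
 n_r(u)\coloneqq\frac{m(u-\frac r2)-m(u+\frac r2)}{2ru},\qquad
 M(z,r)\coloneqq\int_0^\infty e^{-zs}\hat n_r(s)\dd s .
\]
The function $n_r$ is even and Schwartz, and depends smoothly on $r\in\R$. It
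is positive, because $m$ is strictly decreasing on $[0,\infty)$,
$n_r(0)=\mu(r^2/4)/(8\pi^2)$, and $n_0(u)=\mu(u^2)/(8\pi^2)$. Inserting the
definition of $\hat m$ in \eqref{eq:chi}, we find for $\re z>0$ that
\begin{equation}\label{eq:chi2}
 \chi(z,r)=\int_\R\frac{u\,n_r(u)}{u-iz}\dd u
 =\int_\R\frac{u^2n_r(u)}{u^2+z^2}\dd u=\chi(0,r)-zM(z,r).
\end{equation}
Also $\re M(iy,r)=\pi n_r(y)$ for real $y$, and $M(0,r)=\pi n_r(0)>0$. Put
$d(r)\coloneqq D(0,r)$, so that $D=d+\beta zM$.

\begin{Lemma}\label{lem:D}
Let $\re z\ge0$ and $r\ge0$.
\begin{enumerate}
\item For every $\kappa\ge0$, $d(0)=1-\kappa/\kappa_c$, and $D(z,r)\ne0$ if
 $z$ is not real.
\item If $\kappa\le\kappa_c$, then
 \[
  d(r)\ge c\bigl(\kappa_c-\kappa+\min\{r^2,1\}\bigr),\qquad
  |D(z,r)|\ge c\min\{1,d(r)+|z|\}.
 \]
\end{enumerate}
\end{Lemma}

\begin{proof}
An integration by parts gives
\[
 \chi(0,r)=\int_\R n_r\dd u=\frac1{4\pi^2r}\int_0^\infty u\,\mu(u^2)
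 \log\Bigl|\frac{2u+r}{2u-r}\Bigr|\dd u .
\]
Write $\mu(u^2)=\int_u^\infty\nu(v)\dd v$ with $\nu\ge0$. We obtain the
classical Lindhard formula
\[
 \chi(0,r)=\frac1{4\pi^2}\int_0^\infty vL\Bigl(\frac r{2v}\Bigr)\nu(v)\dd v,
 \quad L(x)\coloneqq\frac12+\frac{1-x^2}{4x}\log\Bigl|\frac{1+x}{1-x}\Bigr|.
\]
Here $L(x)=1-\sum_{n\ge1}x^{2n}/(4n^2-1)$ for $0\le x\le1$, and
$L(x)+L(1/x)=1$. Hence $1-L(x)\ge\frac13\min\{x^2,1\}$, and therefore
\[
 \chi(0,0)=\kappa_c^{-1},\qquad
 0<\chi(0,r)\le\kappa_c^{-1}-c\min\{r^2,1\}.
\]
Since $\beta\le\kappa$, this proves the statements on $d$.

As in \cite{LS2}, we next use the imaginary part. If $z$ is not real, then
$\im\chi\neq0$. For $\re z>0$ this follows from the second integral in
\eqref{eq:chi2}, and for $z=iy$ from $\im\chi=-\pi yn_r(y)$. Thus either
$\beta=0$ and $D=1$, or $D$ is not real. This proves (1).

Let $\kappa\le\kappa_c$. For real $z>0$ we have $0<\chi(z,r)<\chi(0,r)$, so
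$D>0$. The only zero of $D$ is therefore $(z,r,\kappa)=(0,0,\kappa_c)$. Near
this point $D=d+\beta M(0,r)z+O(|z|^2)$ with $d\ge0$ and $\beta M(0,r)\ge c$.
As $\re z\ge0$, this gives $|D|\ge c(d+|z|)$. Away from this point
$|D|\ge c$, since $D$ is continuous and tends to $1$ as $|z|+r\to\infty$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:F2} and~\ref{lem:F1}}\label{ss:F}

Fix $r_0\in(0,1/2]$ such that $\hat w\ge1/2$ for $r\le2r_0$. If
$\kappa\ge\kappa_c/2$, let $\Phi(r)$ be a fixed smooth cutoff, equal to $1$
for $r\le r_0$ and to $0$ for $r\ge2r_0$. For $r\le 2r_0$ put
\[
 D_0\coloneqq d(r)+\beta(r)M(0,r)z,\qquad
 h(r)\coloneqq\frac{2r\,d(r)}{\beta(r)M(0,r)},
\]
and define
\begin{equation}\label{eq:F2}
 F_2(t,r)\coloneqq\frac{2r\Phi(r)}{\beta(r)M(0,r)}e^{-th(r)},\qquad
 R\coloneqq\frac1D-1-\frac\Phi{D_0}.
\end{equation}
If $\kappa<\kappa_c/2$, we take $F_2=0$ and $R=1/D-1$.

The Laplace transform of $F_2$ is $\Phi/D_0$. For fixed $r>0$, the function
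$R$ is holomorphic in $\re\lambda>0$, continuous up to the boundary, and
$O(\jb\lambda^{-1})$. By the Paley--Wiener theorem it is the Laplace transform
of some $F_1(\cdot,r)\in L^2(0,\infty)$. This yields \eqref{eq:Green}.

\begin{proof}[Proof of Lemma~\ref{lem:F2}]
We may assume $\kappa\ge\kappa_c/2$ and $r\le2r_0$. As $d$ is smooth and even,
Lemma~\ref{lem:D} gives
\begin{equation}\label{eq:dsymbol}
 |(r\partial_r)^nd|\le C_nr^2\le C_nd,\qquad n\ge1 .
\end{equation}
Hence $cr^3\le h\le C$ and $|(r\partial_r)^nh|\le C_nh$. It follows that
\[
 |(r\partial_r)^n\partial_t^lF_2|\le C_nrh^le^{-th/2}
 \le C_n\jb t^{-l}re^{-ctr^3}.
\]
The part of $\partial_t^l\nabla^jF_2(t)$ at dyadic frequency $N\le2$ thus has
a kernel bounded by $C\jb t^{-l}N^{4+j}e^{-ctN^3}\jb{Nx}^{-4}$. By Young's
inequality its norm from $L^p$ to $L^q$ is at most
$C\jb t^{-l}N^{1+j+\sigma_q-\sigma_p}e^{-ctN^3}$. We conclude by summing
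over $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:F1}]
Let $\tilde R(\omega,r)\coloneqq R(i\omega/(2r),r)$. We claim that
\begin{equation}\label{eq:claim}
 \sup_{r>0}\int_\R\jb\omega^{1/2}
 |(r\partial_r)^n\partial_\omega\tilde R|\dd\omega\le C,\qquad n\le2 .
\end{equation}
Since $\tilde R$ vanishes at $\omega=\pm\infty$, we have
\[
 F_1(t,r)=\frac i{2\pi t}\int_\R(e^{i\omega t}-1)\,
 \partial_\omega\tilde R\dd\omega .
\]
As $|e^{i\omega t}-1|\le2\min\{1,|\omega t|^{1/2}\}$, the claim implies
\begin{equation}\label{eq:F1symbol}
 |(r\partial_r)^nF_1(t,r)|\le Ct^{-1/2}\jb t^{-1/2},\qquad n\le2 .
\end{equation}
The lemma then follows from Mikhlin's multiplier theorem, which requires two
derivatives in $\R^3$. It remains to prove \eqref{eq:claim}.

\smallskip\noindent\underline{\bf Step 1.} Let $r\le r_0$ and $z\in i\R$. We
write $\phi=O_*(\psi)$ if
$|(z\partial_z)^j(r\partial_r)^n\phi|\le C_{j,n}\psi$ for all $j,n$.

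Suppose $\kappa\ge\kappa_c/2$ and $|z|\le1$. By \eqref{eq:dsymbol} and
Lemma~\ref{lem:D}, both $1/D$ and $1/D_0$ are $O_*((d+|z|)^{-1})$. We have
\[
 R+1=\beta\,\frac{M(0,r)-M(z,r)}z\cdot\frac zD\cdot\frac z{D_0},
\]
where the first quotient is smooth, and
\[
 \partial_z\frac zD=\frac{d-\beta z^2\partial_zM}{D^2},\qquad
 \partial_z\frac z{D_0}=\frac d{D_0^2}.
\]
Thus $\partial_zR=O_*(1+d(d+|z|)^{-2})$. For $|z|\ge1$, \eqref{eq:chidecay}
gives
\[
 \partial_zR=\frac{\beta\,\partial_z\chi}{D^2}+\frac{\beta M(0,r)}{D_0^2}
 =O_*(|z|^{-2}).
\]
If $\kappa<\kappa_c/2$, then $|D|\ge c$ and $\partial_zR=O_*(\jb z^{-2})$ for
all $z$.

Each of these majorants is integrable against $\jb z^{1/2}|\mathrm dz|$,
uniformly in $d$. Now $\jb\omega\le\jb z$,
$\partial_\omega=\frac i{2r}\partial_z$, $\mathrm d\omega=2r|\mathrm dz|$, and
$r\partial_r$ at fixed $\omega$ equals $r\partial_r-z\partial_z$. This proves
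\eqref{eq:claim} for $r\le r_0$.

\smallskip\noindent\underline{\bf Step 2.} Let $r\ge r_0$. Then $d\ge c$ and
$|D|\ge c$. The term $\Phi/D_0$ contributes $O(\jb\omega^{-2})$ to
$(r\partial_r)^n\partial_\omega\tilde R$. By \eqref{eq:chi},
\[
 \chi=\frac{H(y_-)-H(y_+)}{2ir},\quad
 y_\pm\coloneqq\frac\omega{2r}\pm\frac r2,\quad
 H(y)\coloneqq\int_0^\infty e^{-iys}\hat m(s)\dd s,
\]
and $|H^{(j)}(y)|\le C_j\jb y^{-1-j}$. At fixed $\omega$ we have
$r\partial_ry_\pm=-y_\pm\pm r$, so
\[
 |(r\partial_r)^nH^{(j)}(y_\pm)|\le Cr^n\jb{y_\pm}^{-1-j}.
\]
Since $|(r\partial_r)^n\beta|\le Cr^{-2}$, the function $(r\partial_r)^nD$ is
bounded for $n\le2$. From
$\partial_\omega(1/D)=\beta\,\partial_\omega\chi/D^2$ we then get
\[
 |(r\partial_r)^n\partial_\omega(1/D)|\le
 Cr^{-2}\bigl(\jb{y_+}^{-2}+\jb{y_-}^{-2}\bigr),\qquad n\le2 .
\]
Finally $\jb\omega^{1/2}\le Cr\jb{y_\pm}^{1/2}$ and
$\mathrm d\omega=2r\dd y_\pm$. This completes the proof of \eqref{eq:claim}.
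\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}

Let $\rho_2$ be the term containing $F_2$ in \eqref{eq:Green}. Put
$\rho_1\coloneqq\rho-\rho_2$ and $V_j\coloneqq-\kappa w*\rho_j$. We have
\[
 \partial_t\rho_2(t)=F_2(0)f(t)+\int_0^t\partial_tF_2(t-s)f(s)\dd s .
\]
For $p\in[3/2,p_2]$, Lemmas~\ref{lem:F2} and~\ref{lem:F1} therefore give
\[
 \|\rho_1(t)\|_p+\|\partial_t\rho_2(t)\|_p\le C\jb t^{-\sigma_p}
 +C\int_0^t\frac{\jb s^{-\sigma_p}\dd s}{(t-s)^{1/2}\jb{t-s}^{1/2}} .
\]
The right side is at most $C_p\jb t^{-1}$ if $p>3/2$, and at most
$C\jb t^{-1}\log(2+t)$ if $p=3/2$. This proves \eqref{eq:l1} and
\eqref{eq:l2}. Estimate \eqref{eq:l3} follows from \eqref{eq:l2} and
\[
 \|\nabla\rho_2(t)\|_{W^{1,3/2}}\le C\int_0^t\jb{t-s}^{-2/3}\jb s^{-1}\dd s
 \le C\jb t^{-2/3}\log(2+t).
\]

Now let $q>3/2$ and $j\in\{0,1\}$ satisfy $j+\sigma_q\le3$, and set
$p\coloneqq\min\{q,p_2\}$. By Sobolev embedding,
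$\|\nabla^jV_1\|_q\le C\|\rho_1\|_p\le C\jb t^{-1}$. To obtain
\eqref{eq:rates} and \eqref{eq:l4}, it is thus enough to show that
\begin{equation}\label{eq:slow}
 \|\nabla^j\rho_2(t)\|_q\le C\jb t^{-(j+\sigma_q)/3}.
\end{equation}
For $t\le8$ this is clear from Lemma~\ref{lem:F2}. For $t\ge8$, put
$e_p\coloneqq(1+j+\sigma_q-\sigma_p)/3$, which is less than $1$ because
$\sigma_p>1$, and define $e_{p_1}$ in the same way. We measure $f(s)$ in
$L^{p_1}$ for $s<t^{1/3}$ and in $L^p$ afterwards. The left side of
\eqref{eq:slow} is then at most a constant times
\[
 t^{-e_{p_1}}\int_0^{t^{1/3}}s^{-\sigma_{p_1}}\dd s
 +t^{-e_p}\int_{t^{1/3}}^{t/2}s^{-\sigma_p}\dd s
 +t^{-\sigma_p}\int_{t/2}^t(t-s)^{-e_p}\dd s .
\]
Since $\sigma_{p_1}<1<\sigma_p$, the first two terms are
$O(t^{-(j+\sigma_q)/3})$. The third is smaller by the factor
$t^{-2(\sigma_p-1)/3}$. \qed

%==========================================================================%
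\section{Global existence of solutions to problem \eqref{eq:H}}
\label{sec:nonlin}
%==========================================================================%

Throughout this section $\kappa\le\kappa_c$. Given $f\in X$, let $\rho$ and
$V=V_1+V_2$ be as in Proposition~\ref{prop:lin}, and define
\[
 Q(t)\coloneqq\cU_V(t,0)(\gamma_\mu+Q_0)-\gamma_\mu,\qquad
 \Psi[f]\coloneqq\rho[Q-Q_L].
\]
If $f=\Psi[f]$, then $\rho[Q]=\rho[Q_L]+f=\rho$, and we have a solution. The
fixed point is provided by the next estimate.

\begin{Proposition}\label{prop:nonlin}
There is $\delta_*>0$ such that, if
$\|f\|_X,\|\tilde f\|_X\le\delta\le\delta_*$, then $\Psi[f]\in X$ and
\[
 \|\Psi[0]\|_X\le C\|Q_0\|_Y,\qquad
 \|\Psi[f]-\Psi[\tilde f]\|_X\le C(\|Q_0\|_Y+\delta)\|f-\tilde f\|_X .
\]
\end{Proposition}

\subsection{The static response}

If $\hat g$ is supported in $\{|k|\le1\}$, let $A[g]$ be the operator with
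momentum kernel
\[
 (2\pi)^{-3}\,\frac{\mu(|\xi|^2)-\mu(|\xi'|^2)}{|\xi|^2-|\xi'|^2}\,
 \hat g(\xi-\xi').
\]
It satisfies $[-\Delta,A[g]]=-[g,\gamma_\mu]$. Hence
\[
 \frac{\mathrm d}{\mathrm ds}\,\cU_0(-s)A[V_2(s)]
 =\cU_0(-s)\bigl(-i[V_2,\gamma_\mu]+A[\partial_sV_2]\bigr).
\]
Since $V_2(0)=0$, integration gives
\begin{equation}\label{eq:normal}
\begin{gathered}
 Q_L(t)=A[V_2(t)]+\int_0^t\cU_0(t-s)P(s)\dd s,\\
 P\coloneqq-i[V_1,\gamma_\mu]-A[\partial_tV_2].
\end{gathered}
\end{equation}
Moreover $i\partial_t(Q-Q_L)=[-\Delta+V,Q-Q_L]+[V,Q_L]$. Duhamel's formula and
\eqref{eq:normal} yield
\begin{equation}\label{eq:split}
 Q(t)-Q_L(t)=\cU_V(t,0)Q_0-i\Theta_1(t)-i\Theta_2(t),
\end{equation}
where
\begin{align*}
 \Theta_1(t)&\coloneqq\int_0^t\cU_V(t,s)\bigl[V(s),A[V_2(s)]\bigr]\dd s,\\
 \Theta_2(t)&\coloneqq\int_0^t\!\!\int_0^\tau
 \cU_V(t,\tau)\bigl[V(\tau),\cU_0(\tau-s)P(s)\bigr]\dd s\dd\tau .
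\end{align*}

\begin{Lemma}\label{lem:Y}
For $1\le q\le\infty$ and $\hat g$ supported in $\{|k|\le1\}$,
\[
 \|[V,\gamma_\mu]\|_{Y^q}\le C\|V\|_{W^{2,q}},\qquad
 \|A[g]\|_{Y^q}\le C\|g\|_q .
\]
If in addition $1/q=2/3+1/\tilde q$, then
\[
 \bigl\|[V,A[g]]\bigr\|_{Y^q}\le C\|\nabla V\|_{W^{1,3/2}}\|g\|_{\tilde q}.
\]
\end{Lemma}

\begin{proof}
The kernel of $[V,\gamma_\mu]$ is $V(x)-V(x')$ times a Schwartz function of
$x-x'$. This gives the first bound.

In the definition of $A[g]$ we may insert a smooth compactly supported cutoff
in $\xi-\xi'$. The divided difference of $\mu$ then becomes a Schwartz
function on $\R^6$. Hence
\[
 A[g](x,x')=\int\mathcal A(x-x'',x'-x'')g(x'')\dd x''
\]
with $\mathcal A\in\mathcal S(\R^6)$. Every derivative of this kernel,
evaluated at $(x,x-y)$, has $L^q_x$ norm at most $C\jb y^{-5}\|g\|_q$. This
gives the second bound.

The kernel of $[V,A[g]]$ is $(V(x)-V(x'))A[g](x,x')$. After applying
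$(1-\Delta_x)(1-\Delta_{x'})$, each term contains either a first or second
derivative of $V$, or the difference $V(x)-V(x')$. The third bound follows
from $\|V-J_yV\|_{3/2}\le|y|\|\nabla V\|_{3/2}$ and H\"older's inequality.
\end{proof}

Together with Proposition~\ref{prop:lin}, and with $\tilde q=3$ and
$\tilde q=4$ in the last two lines, this gives
\begin{equation}\label{eq:sources}
\begin{aligned}
 \|P(t)\|_{Y^{p_2}}&\le C\jb t^{-1}\|f\|_X,\\
 \|P(t)\|_{Y^{3/2}}&\le C\jb t^{-11/12}\|f\|_X,\\
 \|[V,A[V_2]](t)\|_{Y^1}&\le C\jb t^{-5/4}\|f\|_X^2,\\
 \|[V,A[V_2]](t)\|_{Y^{12/11}}&\le C\jb t^{-4/3}\|f\|_X^2 .
\end{aligned}
\end{equation}

\subsection{Bilinear estimates}

The first lemma concerns the free propagator. Its first part is a standard
inequality of Kato--Seiler--Simon type.

\begin{Lemma}\label{lem:free}
Let $2\le\ell<\infty$ and $t\ne0$.
\begin{enumerate}
\item $\|aU_0(t)b\|_{\Sc^\ell}\le C|t|^{-3/\ell}\|a\|_\ell\|b\|_\ell$.
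\item Let $\Lambda$ be $KJ_y$ or $K^2J_y$. If $q_1,q_2\in[\ell,\infty)$ and
 $e\coloneqq3(\frac1{q_1}+\frac1{q_2}-\frac1\ell)\ge0$, then, uniformly
 in $y$,
 \[
  \|aU_0(t)\Lambda b\|_{\Sc^\ell}\le C|t|^{-e}\|a\|_{q_1}\|b\|_{q_2}.
 \]
\end{enumerate}
\end{Lemma}

\begin{proof}
Both operator norms are at most $\|a\|_\infty\|b\|_\infty$. By complex
interpolation it suffices to treat $\ell=2$. Then (1) holds because the kernel
of $U_0(t)$ has modulus $(4\pi|t|)^{-3/2}$. The convolution kernel $k_t$ of
$U_0(t)\Lambda$ satisfies $\|k_t\|_2\le C$ and
$\|k_t\|_\infty\le C|t|^{-3/2}$. Part (2) follows from Young's inequality
applied to $\iint|a(x)|^2|k_t(x-x')|^2|b(x')|^2\dd x\dd x'$.
\end{proof}

In the rest of this subsection we fix $p\in\{p_1,p_2\}$ and write
$\sigma=\sigma_p$ and $\alpha=2p'=6/\sigma$. Potentials are real and bounded
on bounded time intervals, and we set
\[
 [V]_p\coloneqq\sup_{s\ge0}\int_0^\infty|t-s|^{-\sigma/2}\|V(t)\|_{p'}\dd t .
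\]
For the potential of Proposition~\ref{prop:lin}, \eqref{eq:l4} gives
$\|V(t)\|_{p'}\le C\jb t^{-1+\sigma/3}\|f\|_X$. As $\sigma/3<\sigma/2<1$, it
follows that
\begin{equation}\label{eq:small}
 [V]_p\le C\|f\|_X .
\end{equation}

\begin{Lemma}\label{lem:pert}
There is $\eta_*>0$ with the following property. Let
$[V]_p,[\tilde V]_p\le\eta_*$, $\ell\ge2$ and $0\le e\le\sigma/2$. Let $Z$ be
a bounded operator such that $\|aU_0(t)Z\|_{\Sc^\ell}\le t^{-e}\|a\|_\alpha$
for all $t>0$ and $a\in L^\alpha\cap L^\infty$. Then, for $0\le s\le\tau<t$,
\[
 \|aU_V(t,\tau)U_0(\tau-s)Z\|_{\Sc^\ell}\le C(t-s)^{-e}\|a\|_\alpha .
\]
The same bound, multiplied by $[V-\tilde V]_p$, holds for $U_V-U_{\tilde V}$
in place of $U_V$.
\end{Lemma}

\begin{proof}
We expand $U_V(t,\tau)U_0(\tau-s)Z=\sum_{n\ge0}Z_n(t)$, where
\[
 Z_0(t)=U_0(t-s)Z,\qquad
 Z_{n+1}(t)=-i\int_\tau^tU_0(t-t')V(t')Z_n(t')\dd t'.
\]
Assume $\|aZ_n(t)\|_{\Sc^\ell}\le c_n(t-s)^{-e}\|a\|_\alpha$. Factor
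$V=v_1v_2$ with $|v_1|=|v_2|=|V|^{1/2}$, and bound the operator norm of
$aU_0(t-t')v_1$ by Lemma~\ref{lem:free}(1) with exponent $\alpha$. This gives
\[
 \|aZ_{n+1}(t)\|_{\Sc^\ell}\le Cc_n\|a\|_\alpha
 \int_\tau^t(t-t')^{-\sigma/2}(t'-s)^{-e}\|V(t')\|_{p'}\dd t'.
\]
Since $e\le\sigma/2$,
\[
 (t-t')^{-\sigma/2}(t'-s)^{-e}\le2(t-s)^{-e}\min\{t-t',t'-s\}^{-\sigma/2}.
\]
So we may take $c_{n+1}=C[V]_pc_n$, and the series converges if $\eta_*$ is
small. The term $Z_n$ is $n$-linear in $V$, and the argument allows a
different potential in each factor. Replacing $V$ by $\tilde V$ one factor at
a time proves the last statement.
\end{proof}

\begin{Lemma}\label{lem:bil}
Let $[V]_p,[\tilde V]_p\le\eta_*$.
\begin{enumerate}
\item For $1\le q\le p$ and $0\le s<t$,
 \[
  \|\cU_V(t,s)B\|_{\cD^p}\le C(t-s)^{-(\sigma-\sigma_q)}\|B\|_{Y^q}.
 \]
\item For $0\le s<\tau<t$ and every bounded function $W$,
 \[
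  \bigl\|\cU_V(t,\tau)[W,\cU_0(\tau-s)B]\bigr\|_{\cD^p}\le
  \frac{C\,\|W\|_{12/7}\|B\|_{Y^{3/2}}}
  {(t-\tau)^{\sigma/2}(t-s)^{\sigma/2}(\tau-s)^{3/4}} .
 \]
\end{enumerate}
Both bounds, multiplied by $[V-\tilde V]_p$, hold for
$\cU_V-\cU_{\tilde V}$ in place of $\cU_V$.
\end{Lemma}

\begin{proof}
With $g_y(x)\coloneqq\tilde B(x,x-y)$ we have
\begin{equation}\label{eq:atoms}
 B=\int Kg_yJ_yK\dd y,\qquad\|B\|_{Y^q}=\int\|g_y\|_q\dd y .
\end{equation}
It therefore suffices to consider $B=KgJ_yK$, with $\|g\|_q$ in place of
$\|B\|_{Y^q}$. Functions are factored below into powers of their modulus, with
the phase put in one factor, so that H\"older's inequality is an equality.

For (1), write $g=g_1g_2$ with $g_1,g_2\in L^{2q}$. Then
\[
 a\,(\cU_V(t,s)B)\,b=\bigl(aU_V(t,s)Kg_1\bigr)
 \bigl(\bar b\,U_V(t,s)KJ_{-y}\bar g_2\bigr)^* .
\]
Lemmas~\ref{lem:free}(2) and~\ref{lem:pert} bound each factor in $\Sc^2$, with
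$e=3(\frac1\alpha+\frac1{2q}-\frac12)=(\sigma-\sigma_q)/2$.

For (2), the two terms of the commutator are exchanged by taking adjoints, so
we treat the one with $W$ on the left. Define
\[
 \frac1{q_1}=\frac7{12}-\frac\sigma6,\qquad
 \frac1{q_2}=\frac16+\frac\sigma6,\qquad
 \frac1\ell=\frac12-\frac\sigma6 .
\]
Since $1/2\le\sigma\le3/2$, we have $q_1,q_2\ge2$ and $2\le\ell\le\alpha$.
Write $W=v_1v_2$ with $v_1\in L^\alpha$, $v_2\in L^{q_1}$, and $g=g_1g_2$ with
$g_1\in L^{q_2}$, $g_2\in L^\ell$. After multiplication by $a$ and $b$, the
operator to be estimated is
\[
 \bigl(aU_V(t,\tau)v_1\bigr)\bigl(v_2U_0(\tau-s)Kg_1\bigr)
 \bigl(\bar b\,U_V(t,\tau)U_0(\tau-s)KJ_{-y}\bar g_2\bigr)^* .
\]
By Lemmas~\ref{lem:free} and~\ref{lem:pert},
\begin{align*}
 \|aU_V(t,\tau)v_1\|_{\Sc^\alpha}
  &\le C(t-\tau)^{-\sigma/2}\|a\|_\alpha\|v_1\|_\alpha,\\
 \|v_2U_0(\tau-s)Kg_1\|_{\Sc^2}
  &\le C(\tau-s)^{-3/4}\|v_2\|_{q_1}\|g_1\|_{q_2},\\
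 \|\bar b\,U_V(t,\tau)U_0(\tau-s)KJ_{-y}\bar g_2\|_{\Sc^\ell}
  &\le C(t-s)^{-\sigma/2}\|b\|_\alpha\|g_2\|_\ell .
\end{align*}
As $\frac1\alpha+\frac12+\frac1\ell=1$, the product is trace class with the
required bound. For the differences, replace $U_V$ by $U_{\tilde V}$ in one
factor at a time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonlin}]
By \eqref{eq:small}, Lemma~\ref{lem:bil} applies if $\delta_*$ is small. We
estimate the three terms of \eqref{eq:split} in $\cD^p$.

\smallskip\noindent\underline{\bf Step 1.} Lemma~\ref{lem:bil}(1), with $q=p$
for $t\le1$ and $q=1$ for $t\ge1$, gives
\[
 \|\cU_V(t,0)Q_0\|_{\cD^p}\le C\jb t^{-\sigma}\|Q_0\|_Y .
\]

\smallskip\noindent\underline{\bf Step 2.} For $\Theta_1$ we use
Lemma~\ref{lem:bil}(1) and \eqref{eq:sources}. Note that $\sigma_{12/11}=1/4$
and $\sigma-1/4<1$. For $t\le1$ the choice $q=12/11$ gives the bound
$C\|f\|_X^2$. For $t\ge1$ we take $q=1$ when $s<t/2$ and $q=12/11$ otherwise.
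Then
\begin{align*}
 \|\Theta_1(t)\|_{\cD^p}&\le C\|f\|_X^2
 \Bigl(t^{-\sigma}\int_0^{t/2}\jb s^{-5/4}\dd s
 +t^{-4/3}\int_{t/2}^t(t-s)^{\frac14-\sigma}\dd s\Bigr)\\
 &\le Ct^{-\sigma}\|f\|_X^2 .
\end{align*}

\smallskip\noindent\underline{\bf Step 3.} By \eqref{eq:l4},
$\|V(\tau)\|_{12/7}\le C\jb\tau^{-5/12}\|f\|_X$. Lemma~\ref{lem:bil}(2) and
\eqref{eq:sources} thus give $\|\Theta_2(t)\|_{\cD^p}\le CI(t)\|f\|_X^2$,
where
\[
 I(t)\coloneqq\int_0^t\!\!\int_0^\tau
 \frac{\jb\tau^{-5/12}\jb s^{-11/12}}
 {(t-\tau)^{\sigma/2}(t-s)^{\sigma/2}(\tau-s)^{3/4}}\dd s\dd\tau .
\]
Each singular factor has exponent less than $1$, and the total order at
$s=\tau=t$ is $\sigma+3/4<2$. Hence $I(t)\le Ct^{5/4-\sigma}\le C$ for
$t\le1$.

Let $t\ge1$. Since
$\int_0^\tau(\tau-s)^{-3/4}\jb s^{-11/12}\dd s\le C\jb\tau^{-2/3}$, the region
$\tau<t/2$ contributes at most
\[
 Ct^{-\sigma}\int_0^\infty\jb\tau^{-13/12}\dd\tau\le Ct^{-\sigma}.
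\]
In the region $\tau>t/2$ we replace $\jb\tau,\jb s$ by $\tau,s$ and rescale by
$t$. The rescaled integral converges, and the contribution is at most
$Ct^{-\sigma-1/12}$. Thus $I(t)\le C\jb t^{-\sigma}$.

\smallskip\noindent\underline{\bf Step 4.} The function $\Psi[f]$ is real,
since $Q-Q_L$ is self-adjoint. It is weakly measurable in $t$ with values in a
separable space, hence measurable. Steps 1--3 show that $\Psi[f]\in X$ and
give the bound for $\Psi[0]$.

When the propagator is held fixed, $\Theta_1$ and $\Theta_2$ are quadratic in
$f$, and Steps 2 and 3 bound the corresponding bilinear maps. A change of the
propagator gives the same bounds with the extra factor
$[V-\tilde V]_p\le C\|f-\tilde f\|_X$. Together these prove the Lipschitz
estimate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $\varepsilon\coloneqq\|Q_0\|_Y$ and $\delta\coloneqq2C\varepsilon$, with
$C$ from Proposition~\ref{prop:nonlin}. If $\varepsilon$ is small, $\Psi$ is a
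contraction of the closed ball of radius $\delta$ in $X$. Its fixed point
satisfies
\begin{equation}\label{eq:fixed}
 \|f\|_X\le C\varepsilon,\qquad\|f-\Psi[0]\|_X\le C\varepsilon^2 .
\end{equation}
The operator $Q_L(t)$ belongs to $\cD^{p_2}$, by Lemma~\ref{lem:Y} and by
Lemma~\ref{lem:bil}(1) for the free propagator. So $Q(t)$ is locally trace
class, and we have a global solution. The bounds \eqref{eq:rates} follow from
Proposition~\ref{prop:lin}, and uniqueness is Proposition~\ref{prop:unique}.

It remains to study $Q$ in $\Sc^2$. By \eqref{eq:normal} and Duhamel's
formula,
\begin{equation}\label{eq:profile}
 \cU_0(-t)Q(t)=\cU_0(-t)A[V_2(t)]+\int_0^t\cU_0(-s)P(s)\dd s
 +\Omega(t)Z(t)\Omega(t)^*,
\end{equation}
where
\[
 \Omega(t)\coloneqq U_0(-t)U_V(t,0),\qquad
 Z(t)\coloneqq Q_0-i\int_0^t\cU_V(0,\tau)[V,Q_L](\tau)\dd\tau .
\]
We have $\|Kg_1\|_{\Sc^2}\le C\|g_1\|_2$, and
$\|g_2K\|_{L^2\to L^2}\le C\|g_2\|_q$ for $2\le q\le\infty$. Hence
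\eqref{eq:atoms} gives $\|B\|_{\Sc^2}\le C\|B\|_{Y^q}$ for $1\le q\le2$. In
particular the first term of \eqref{eq:profile} has norm at most
$C\|V_2(t)\|_2\le C\varepsilon\jb t^{-1/2}$.

For the second term we use \eqref{eq:atoms}, cyclicity of the trace, and
Lemma~\ref{lem:free}(2) with $\Lambda=K^2J_y$, $\ell=2$ and $q_1=q_2=2p_2$.
Together with \eqref{eq:sources}, they give
\[
 \bigl|\Tr\bigl(P(s)^*\,\cU_0(s-s')P(s')\bigr)\bigr|
 \le C\varepsilon^2|s-s'|^{-3/4}\jb s^{-1}\jb{s'}^{-1}.
\]
The right side is integrable on $(0,\infty)^2$. So the second term is
$O(\varepsilon)$ and converges in $\Sc^2$.

For the third term, factor $g_y=g_1g_2$ in \eqref{eq:atoms} with $g_1\in L^2$
and $g_2\in L^6$. Lemma~\ref{lem:free}(2) gives
\[
 \|V(\tau)\,\cU_0(\tau-s)P(s)\|_{\Sc^2}
 \le C(\tau-s)^{-3/4}\|V(\tau)\|_4\|P(s)\|_{Y^{3/2}}.
\]
With \eqref{eq:l4} and \eqref{eq:sources} we obtain
$\|[V,Q_L](\tau)\|_{\Sc^2}\le C\varepsilon^2\jb\tau^{-5/4}$. Thus $Z(t)$ is
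$O(\varepsilon)$ and converges in $\Sc^2$.

Finally let $\varphi\in\mathcal S(\R^3)$. Lemma~\ref{lem:pert} with $p=p_2$
applies to a multiple of $|\varphi\rangle\langle\varphi|$, and gives
\[
 \|\partial_t\Omega(t)\varphi\|_2=\|V(t)U_V(t,0)\varphi\|_2
 \le C_\varphi t^{-9/16}\|V(t)\|_{16/3}\le C_\varphi t^{-9/16}\jb t^{-13/16}.
\]
So the unitary operators $\Omega(t)$ converge strongly. It follows that
$\Omega(t)Z(t)\Omega(t)^*$ converges in $\Sc^2$. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}}

Choose a radial function $\zeta\neq0$ such that $\hat\zeta\ge0$ is smooth and
supported in $\{1\le|k|\le2\}$, and set
\[
 \mathcal J(t)\coloneqq\int V(t,x)\zeta(t^{-1/3}x)\dd x
 =(2\pi)^{-3}\int\hat V(t,t^{-1/3}k)\hat\zeta(k)\dd k .
\]
Since $|\mathcal J(t)|\le Ct^{1-1/q}\|V(t)\|_q$, it is enough to show that
$\liminf_{t\to\infty}|\mathcal J(t)|>0$.

We have $\Psi[0]=\varepsilon S$, where
\begin{equation}\label{eq:S}
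 \hat S(s,k)=\int e^{-2isk\cdot\xi}\,
 \hat Q_*\bigl(\xi+\tfrac k2,\xi-\tfrac k2\bigr)\dd\xi,\qquad
 |\hat S(s,k)|\le C\jb{s|k|}^{-2}.
\end{equation}
By \eqref{eq:fixed} and \eqref{eq:l4} with $q=\infty$, the source
$f-\varepsilon S$ contributes at most $C\varepsilon^2$ to $\mathcal J(t)$. For
the source $S$, \eqref{eq:F1symbol} and \eqref{eq:S} show that
$\hat V_1(t,t^{-1/3}k)=O(t^{-2/3})$ on the support of $\hat\zeta$.

It remains to compute the slow part for the source $S$. As $\kappa=\kappa_c$,
the quotient $h(r)/r^3$ has a limit $h_3\in(0,\infty)$ as $r\to0$. In the time
integral defining $\hat V_2(t,t^{-1/3}k)$, substitute $s=t^{1/3}s'/|k|$. By
\eqref{eq:F2}, \eqref{eq:S} and dominated convergence,
$\hat V_2(t,t^{-1/3}k)$ converges boundedly to
\[
 -\frac{2e^{-h_3|k|^3}}{M(0,0)}\int_0^\infty\!\!\int
 e^{-2is'\xi\cdot k/|k|}\,\hat Q_*(\xi,\xi)\dd\xi\dd s'.
\]
The average of the double integral over the directions $k/|k|$ equals
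\[
 \int_0^\infty\!\!\int\frac{\sin(2s'|\xi|)}{2s'|\xi|}\,
 \hat Q_*(\xi,\xi)\dd\xi\dd s'=\frac\pi4\,\Gamma .
\]
Therefore
$\liminf_{t\to\infty}|\mathcal J(t)|\ge c|\Gamma|\varepsilon-C\varepsilon^2$,
which is positive for small $\varepsilon$. \qed

%==========================================================================%
\appendix
\section{Uniqueness, and instability above the threshold}\label{sec:app}
%==========================================================================%

Here $p=p_2$, and constants may depend on $\kappa$. For two potentials $W$ and
$V$, put
\[
 \mathcal Q[W,V](t)\coloneqq\cU_W(t,0)Q_0
 -i\int_0^t\cU_W(t,s)[V(s),\gamma_\mu]\dd s .
\]
Every solution satisfies $Q=\mathcal Q[V,V]$. Let $[W]_{p,t}$ denote $[W]_p$
with $W$ set to zero after time $t$. If
$[W]_{p,t},[\tilde W]_{p,t}\le\eta_*$, then Lemma~\ref{lem:Y} and
Lemma~\ref{lem:bil}(1) with $q=p$ give
\begin{equation}\label{eq:local}
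\begin{aligned}
 &\|\mathcal Q[W,V](t)-\mathcal Q[\tilde W,\tilde V](t)\|_{\cD^p}\\
 &\quad\le C[W-\tilde W]_{p,t}
 \Bigl(\|Q_0\|_Y+\int_0^t\|V\|_{W^{2,p}}\dd s\Bigr)
 +C\int_0^t\|V-\tilde V\|_{W^{2,p}}\dd s .
\end{aligned}
\end{equation}
For $V=-\kappa w*\rho$ we have $\|V\|_{p'}\le C\|V\|_{W^{2,p}}\le C\|\rho\|_p$.
So a time interval of length $\eta\le1$ contributes at most
$C\eta^{7/16}\sup\|\rho\|_p$ to $[V]_p$.

\begin{Proposition}\label{prop:unique}
Under the assumptions of Theorem~\ref{thm:main}, every solution on $[0,T)$
coincides with the one constructed in Section~\ref{sec:nonlin}.
\end{Proposition}

\begin{proof}
We may assume that the constructed solution has $[V]_p\le\eta_*/2$. Let
$\tilde\rho$ be the density of another solution, and suppose that
$\tilde\rho=\rho$ on $[0,T_0)$, where $0\le T_0<T$. For small $\eta$ we have
$[\tilde V]_{p,T_0+\eta}\le\eta_*$, and \eqref{eq:local} gives
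\[
 \sup_{t\le T_0+\eta}\|\rho-\tilde\rho\|_p
 \le C(T_0)\,\eta^{7/16}\sup_{t\le T_0+\eta}\|\rho-\tilde\rho\|_p .
\]
Hence the densities agree beyond $T_0$, and therefore on all of $[0,T)$.
\end{proof}

The last proof is a bootstrap from linear to nonlinear instability, of the
kind introduced by Guo and Strauss \cite{GS}.

\begin{Proposition}\label{prop:unstable}
Let $\kappa>\kappa_c$. There are $\theta_*>0$ and data $Q_0\ge0$, arbitrarily
small in $Y$, for which no global solution satisfies
$\sup_t\|\rho(t)\|_{8/5}<\theta_*$.
\end{Proposition}

\begin{proof}
We regard $D$ as a function of $(\lambda,r)$. For small $r>0$ it is negative
at $\lambda=0$, and it tends to $1$ as $\lambda\to\infty$. So it has zeros in
$\re\lambda>0$. These are real by Lemma~\ref{lem:D}(1), and bounded because
$\mathcal K$ is bounded. Let $\lambda_0$ be their supremum over all $r>0$.
Choose a zero $(\lambda_1,r_1)$ and numbers $\lambda_2,\lambda_3$ with
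\[
 \lambda_2<\lambda_1\le\lambda_0<\lambda_3<2\lambda_2 .
\]

Let $G=\mathcal K+\mathcal K*G$ be the resolvent kernel of
\eqref{eq:Volterra}, with convolution in time. On each half-plane
$\re\lambda\ge\lambda'>\lambda_0$ we have $|D|\ge c$, since $D$ is continuous
up to $r=0$, has no zeros, and tends to $1$ as $|\lambda|+r\to\infty$. By
Plancherel's theorem and the Cauchy--Schwarz inequality,
$\sup_r\|e^{-\lambda_3t}G\|_{L^1_t}<\infty$. The functions
$(r\partial_r)^n\mathcal K$ are bounded for $n\le2$, and
\[
 r\partial_rG=(\delta_0+G)*(\delta_0+G)*r\partial_r\mathcal K,
\]
where $\delta_0$ is the Dirac mass at $t=0$. It follows that
$|(r\partial_r)^nG|\le Ce^{\lambda_3t}$ for $n\le2$. By Mikhlin's theorem,
\begin{equation}\label{eq:G}
 \|G(t)\|_{L^p\to L^p}\le Ce^{\lambda_3t}.
\end{equation}

Take $\hat Q_*(\xi,\xi')=e^{-|\xi|^2-|\xi'|^2}$, so that $\hat S>0$ in
\eqref{eq:S}. Put $\rho_*\coloneqq S+G*S$ and
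$N(T)\coloneqq\sup_{t\le T}e^{-\lambda_2t}\|\rho_*(t)\|_p$. If $N$ were
bounded, the Laplace transform of $\hat\rho_*$ at $\lambda_1$ would belong to
$L^{p'}_k$. This is impossible. Indeed, its product with $D(\lambda_1,\cdot)$
is positive and continuous, while $D(\lambda_1,\cdot)$ is smooth and vanishes
on the sphere $|k|=r_1$.

Hence there are times $T$ with $N(T)\ge1$ arbitrarily large and
$e^{-\lambda_2T}\|\rho_*(T)\|_p\ge N(T)/2$. For a small $\theta>0$ set
\[
 E(t)\coloneqq\theta e^{-\lambda_2(T-t)},\qquad
 \varepsilon\coloneqq E(0)/N(T),\qquad Q_0\coloneqq\varepsilon Q_* .
\]
Then $\varepsilon\|\rho_*\|_p\le E$ on $[0,T]$ and
$\varepsilon\|\rho_*(T)\|_p\ge\theta/2$.

Consider a global solution with this datum. The function
$\rho-\varepsilon\rho_*$ solves \eqref{eq:Volterra} with source
$\rho[\mathcal Q[V,V]-\mathcal Q[0,V]]$. Suppose that $\|\rho\|_p\le2E$ on
$[0,t)$, where $t\le T$. Then $[V]_{p,s}\le CE(s)$ for $s\le t$, and by
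\eqref{eq:local} the source has $L^p$ norm at most $CE(s)^2$. Since
$\lambda_3<2\lambda_2$, \eqref{eq:G} gives
\[
 \|\rho(t)-\varepsilon\rho_*(t)\|_p\le CE(t)^2\le E(t)/4,
\]
provided $\theta$ is small, independently of $T$. As $\rho$ is locally
bounded, prolonging the interval by $\eta$ changes these bounds only by
$O(\eta^{7/16})$. So the inequality $\|\rho\|_p\le2E$ propagates up to time
$T$. We conclude that $\|\rho(T)\|_p\ge\theta/4\eqqcolon\theta_*$.
\end{proof}

\end{document}
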